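\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\grE}{\mathsf{E}}
\newcommand{\SK}{\mathrm{SK}_1}
\newcommand{\SL}{\mathrm{SL}_1}
\newcommand{\Hm}{\widehat H^{-1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
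\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\begin{document}
\title{Galois cohomology does not detect $SK_1$ of a division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $n\ge2$ we construct a division algebra $D$ over a field of
cohomological dimension~$4$ with $\SK(D)\cong\Z/n\Z$, on which every invariant
with values in Galois cohomology vanishes, whatever its degree and torsion
coefficients. The invariants of Suslin, Kahn--Levine and Kahn vanish on $\SK(D)$
as well.
\end{abstract}

\section{Introduction}

Let $A$ be a central simple algebra over a field $F$, with reduced norm $\Nrd_A$.
Its reduced Whitehead group is
$$
\SK(A)\,=\,\SL(A)\big/[A^*,A^*],\qquad\text{where}\quad
\SL(A)\,=\,\{y\in A^*\mid \Nrd_A(y)=1\}.
$$
In \cite{S1} Suslin proposed to study this group through a homomorphism
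\begin{equation}\label{suslinmap}
\SK(A)\,\longrightarrow\,
H^4(F,\mu_m^{\otimes3})\big/\,[A]\cup H^2(F,\mu_m^{\otimes2}),
\qquad m=\ind(A),
\end{equation}
natural in $F$. The basic question raised by this approach is whether Galois
cohomology detects $\SK$: given a nontrivial element of $\SK(A)$, is there a
cohomological invariant, of degree four or of any other degree, which does not
vanish on it? We show that the answer is no, by proving the following.

\begin{theorem}\label{th:main}
For every integer $n\ge2$ there are fields $\C\subseteq K\subseteq K'$, with
$\cd(K)=4$, and a division algebra $D$ of degree $n^4$ and exponent $n^3$ with
center $K$, having these properties:
\begin{enumerate}
\item[(a)] $\SK(D)$ is cyclic of order $n$, generated by the class of a primitive
$n^4$-th root of unity in $K$.
\item[(b)] The homomorphism $\SK(D)\to\SK(D\otimes_KK')$ is trivial.
\item[(c)] The restriction $H^j(K,N)\to H^j(K',N)$ is injective for every $j\ge0$
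and every discrete torsion Galois module $N$ over $K$.
\item[(d)] For every $r\in\Z$ and every positive multiple $m$ of $n^3$,
restriction from $K$ to $K'$ is injective on the quotients
$$
H^4(K,\mu_m^{\otimes3})\big/\,r[D]\cup H^2(K,\mu_m^{\otimes2})
\quad\text{and}\quad
H^4(K,\Q/\Z(3))\big/\,r[D]\cup K_2(K).
$$
\end{enumerate}
\end{theorem}

So any normalized invariant which is natural in the field and takes its values in
one of the groups in (c) or (d) is zero on all of $\SK(D)$. Likewise, unramified
cohomology does not separate any two of the $n$ classes of $R$-equivalence on the
algebraic group defined by $\SL(D)$. These consequences are stated precisely at
the end of \S\,4.

The earlier results point the other way. Suslin constructed a variant of
\eqref{suslinmap} in \cite{S1} and a map of the conjectured form in \cite{S2}.
Further invariants with values in groups as in (c) and (d) were given by Kahn and
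Levine \cite{KL} and by Kahn \cite{K}. Wouters \cite{Wo} compared several of them
and studied their nonvanishing on Platonov's examples \cite{Pl}. For algebras of
degree $4$, the group $\SK(A)$ embeds in a quotient of a degree four cohomology
group, by Rost's theorem for biquaternion algebras (see \cite{M2}) and its
extension by Merkurjev \cite{M3}. Recently Baek and Merkurjev \cite{BM} proved
that $\SK(A)$ is generically nontrivial whenever $\ind(A)$ is not squarefree.
Their proof uses algebraic cycles, and it leaves open whether the elements it
produces are visible in Galois cohomology.

An injective invariant of degree at least four would show that $\SK$ vanishes over
fields of cohomological dimension three, as is conjectured following Suslin (see
\cite{Bh}). Th.~\ref{th:main} rules out a general proof of this kind with any of
the targets in (c) or (d). It does not decide that conjecture, since our field
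has dimension four.

The source of the example is that the $\SK$ of a valued division algebra depends
on the index of its residue algebra. Over a field of cohomological dimension two,
an index which exceeds the exponent can be lowered by an extension that kills no
cohomology class. Fields of dimension two with such algebras go back to Merkurjev
\cite{M1}, who also used them to show that the image of the reduced norm need not
be the kernel of the cup product with $[A]$; see \cite{M2}. Our theorem is a
counterpart of that result for the kernel of the reduced norm. The computation of
$\SK(D)$ follows the valuation-theoretic method of Platonov \cite{Pl} and Ershov
\cite{E}, in the graded form given by Hazrat and Wadsworth \cite{HW}. We control
the field extensions by treating their divisor groups as permutation modules. This
technique is due to Colliot-Th\'el\`ene and Sansuc \cite{CTS1}, \cite{CTS2}, and it
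is applied to reduced Whitehead groups in \cite[\S\,5]{HW} and \cite[\S\,3]{WY}.

\section{Symbol algebras and Galois cohomology}

This section collects the known facts needed in the proof. From now on all fields
contain $\C$. We put $\zeta_m=e^{2\pi i/m}$, and use these roots of unity to
identify $\mu_m^{\otimes j}$ with $\Z/m\Z$. Brauer groups are written additively.

For $x,y\in F^*$, the symbol algebra $(x,y)_m$ has generators $I,J$ with $I^m=x$,
$J^m=y$ and $IJ=\zeta_mJI$. Its Brauer class, denoted in the same way, is
bimultiplicative and alternating in $x,y$, and
\begin{equation}\label{symb}
l\cdot(x,y)_{lm}\,=\,(x,y)_m .
\end{equation}
If $X$ is the Severi--Brauer variety of an algebra of exponent $e$, then the degree
identifies $\Pic(X)$ with $e\Z$. For these facts see \cite{GS}.

Let $F=\kappa((s))((t))$. Its absolute Galois group is
$\widehat\Z^2\times\Gal(\bar\kappa/\kappa)$, compatibly with extensions of $\kappa$,
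and $\cd(F)=\cd(\kappa)+2$. With coefficients in $\Z/m\Z$,
\begin{equation}\label{laurent}
H^j(F)\,=\,H^j(\kappa)\,\oplus\,H^{j-1}(\kappa)(s)\,\oplus\,H^{j-1}(\kappa)(t)
\,\oplus\,H^{j-2}(\kappa)(s)(t),
\end{equation}
where $(x)\in H^1(F)$ is the Kummer class of $x$, and $(x)(x)=0$. See \cite{Se} and
\cite{GS}.

We will use three published theorems.

\begin{lemma}\label{lem:known}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose that the reduced norm is surjective for every central simple
algebra over every finite extension of $F$. Then $\cd(F)\le2$.
\item[(b)] Under the same hypothesis, $\SK(A)=1$ for every central simple algebra
$A$ over a finite extension of $F$.
\item[(c)] Let $D$ be a central division algebra over a Henselian valued field of
residue characteristic $0$, and let $\mathfrak m_D$ be the maximal ideal of its
valuation ring. Then $\SL(D)\cap(1+\mathfrak m_D)\subseteq[D^*,D^*]$.
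\end{enumerate}
\end{lemma}

Part (a) is due to Merkurjev and Suslin; see \cite[Th.~24.8]{S0} or
\cite[Ch.~II, \S\,4.5]{Se}. Part (b) is Yanchevski\u\i's theorem \cite{Y}. Part (c)
is Platonov's congruence theorem, proved in this generality in
\cite[Appendix~B]{HW}.

For a finite group $G$ and a $G$-module $P$, we have $\Hm(G,P)=\ker(N_G)/I_GP$,
where $N_G$ is the norm and $I_G$ is the augmentation ideal. A \emph{permutation
module} for a profinite group is a free abelian group with a base permuted by the
group, with open stabilizers.

\begin{lemma}\label{lem:perm}
Let $M/F$ be a Galois extension with group $G$, and let $P$ be a permutation
$G$-module.
\begin{enumerate}
\item[(a)] Every exact sequence $1\to M^*\to W\to P\to0$ of discrete $G$-modules
splits.
\item[(b)] If $G$ is finite, then $\Hm(G,P)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hilbert's Theorem~90, a base element of $P$ with stabilizer $H$ has a preimage
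in $W$ fixed by $H$. Choosing such a preimage for one element of each orbit and
translating by $G$ gives the splitting. Part (b) follows from Shapiro's lemma and
$\Hm(H,\Z)=0$.
\end{proof}

\section{Divisor groups and extensions of the ground field}

We need two kinds of extensions. The first lowers the cohomological dimension
while preserving indices. The second will lower an index while preserving
cohomology.

Let $L/F$ be a finite extension, $B$ a central simple $L$-algebra, and
$\lambda\in L^*$. Let $Y_0$ be the $L$-variety of elements of $B$ with reduced norm
$\lambda$, and let
$$
Y\,=\,Y(L,B,\lambda)\,=\,R_{L/F}(Y_0)
$$
be its Weil restriction. Over $\bar F$, the variety $Y$ is a product of special
linear groups. Part (a) of the next lemma is a known property of torsors under
simply connected groups (cf.~\cite{SV}, \cite{Pa}); we include a short proof.

\begin{lemma}\label{lem:torsor}
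Let $M/F$ be a finite Galois extension with group $G$.
\begin{enumerate}
\item[(a)] For every central simple $M$-algebra $A$, we have
$\ind(A\otimes_MM(Y))=\ind(A)$.
\item[(b)] The map $\Hm(G,M^*)\to\Hm(G,M(Y)^*)$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $d=\deg(B)$, let $X_0$ be the Severi--Brauer variety of $B$, and let $\II$
be its tautological bundle of $d$-dimensional right ideals. Right multiplication
identifies $B^{\mathrm{op}}\otimes\OO_{X_0}$ with $\End(\II)$, and the reduced norm
with the determinant. Thus $Y_0\times X_0$ is the bundle of endomorphisms
$\varphi$ of $\II$ with $\det(\varphi)=\lambda$. The reduced trace
$\II\to\OO_{X_0}$ is surjective, so its kernel $\II_0$ is a subbundle of rank
$d-1$. Let $W_0$ be the open subvariety of the vector bundle $\Hom(\II_0,\II)$
consisting of the injective maps. Restriction to $\II_0$ makes $Y_0\times X_0$ a
torsor over $W_0$ under the vector bundle $\Hom(\II/\II_0,\varphi(\II_0))$.

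Now apply $R_{L/F}$, extend scalars to $M$, and put $X=R_{L/F}(X_0)_M$. We find
that $Y_M\times X$ is a torsor under a vector bundle over an open subvariety of a
vector bundle over $X$.

For an $M$-variety $V$, let $K_0'(V,A)$ be the Grothendieck group of coherent
$\OO_V\otimes A$-modules. By homotopy invariance and localization
\cite[\S\,7]{Q}, the pullback
$$
\mathrm{pr}_X^*\colon K_0'(X,A)\to K_0'(Y_M\times X,A)
$$
is surjective. (The coefficients $A$ are harmless: by \cite[\S\,8]{Q}, the group
$K_0'(V,A)$ is naturally a direct summand of $K_0'$ of the product of $V$ with a
Severi--Brauer variety.) Choose a coherent $\OO_{Y_M}\otimes A$-module $\mathcal F$
whose generic fiber is a simple $A\otimes_MM(Y)$-module, and write
$\mathrm{pr}_Y^*[\mathcal F]=\mathrm{pr}_X^*(\xi)$. Since $X$ is geometrically a
product of projective spaces, $\OO_X$ has no higher cohomology. Pushing forward to
$Y_M$ therefore shows that $[\mathcal F]$ is the pullback of the Euler
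characteristic $\chi(X,\xi)\in K_0(A)$. Taking dimensions at the generic point, we
see that $\deg(A)\ind(A\otimes_MM(Y))$ is a multiple of $\deg(A)\ind(A)$. This
proves (a).

(b) Over $\bar F$, the variety $Y$ has trivial Picard group and only constant
units. By Hilbert's Theorem~90 the same holds over $M$. So there is an exact
sequence of $G$-modules
$$
1\longrightarrow M^*\longrightarrow M(Y)^*\longrightarrow\Div(Y_M)
\longrightarrow0.
$$
As $\Div(Y_M)$ is a permutation module, Lemma~\ref{lem:perm} gives the result.
\end{proof}

Fix $n\ge2$. The tower in the next proof is of the type used in \cite{M1} and
\cite{Du}.

\begin{proposition}\label{prop:k}
There is a field $k$ with elements $u,v,a,b\in k^*$ such that:
\begin{enumerate}
\item[(a)] The reduced norm is surjective for every central simple algebra over
every finite extension of $k$, and $\cd(k)=2$.
\item[(b)] The field $M=k(u_1,v_1)$, where $u_1^n=u$ and $v_1^n=v$, is Galois over
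$k$ with group $G\cong(\Z/n\Z)^2$.
\item[(c)] $\Delta=(u_1,v_1)_n\otimes_M(a,b)_n$ is a division algebra over $M$.
\item[(d)] $\Hm(G,M^*)$ is cyclic of order $n$, generated by the class of
$\zeta_{n^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $k_0=\C((u))((v))((a))((b))$ and $M_0=\C((u_1))((v_1))((a))((b))$.
Then (b) is clear for $k_0$. So is (c), as the algebra is an iterated twisted
Laurent series ring over $\C$. As a $G$-module, $M_0^*$ is the direct product of
the group of principal units, which is uniquely divisible, and the group $V$
generated by $\C^*$ and $u_1,v_1,a,b$. The elements of norm $1$ in $V$ are those of
$\mu_{n^2}$, and $I_GV=\mu_n$. Hence (d) holds for $k_0$.

Given $k_i$, let $k_{i+1}$ be the free composite of the function fields of all the
$k_i$-varieties $Y(L,B,\lambda)$, taken up to isomorphism of the triples. Set
$k=\bigcup_ik_i$. Each $k_{i+1}$ is a direct limit of fields obtained from $k_i$ by
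finitely many extensions of the kind in Lemma~\ref{lem:torsor}. These extensions
are regular, so (b) persists, and by that lemma (c) and (d) persist too.

Any triple $(L,B,\lambda)$ over $k$ descends to some $k_i$, and the corresponding
variety has a $k_{i+1}$-point. Thus $\lambda$ is a reduced norm from $B$. By
Lemma~\ref{lem:known}(a) we get $\cd(k)\le2$, and equality holds by (c).
\end{proof}

We keep this field $k$, and write $\Gamma=\Gal(\kb/k)$. Let
$S=\Spec k[\gamma^{\pm1},\delta^{\pm1}]$, and consider the Azumaya algebra
$$
\mathcal A\,=\,(u,v)_{n^3}\otimes(a,b)_n\otimes
(u\gamma^n,v\delta^n)_{n^3}^{\mathrm{op}}
$$
over $S$. Let $Z\to S$ be its Severi--Brauer scheme. Then $Z$ is a smooth,
geometrically integral $k$-variety. Put $k'=k(Z)$. Since $k'$ splits $\mathcal A$,
\begin{equation}\label{relation}
(u,v)_{n^3}+(a,b)_n\,=\,(u\gamma^n,v\delta^n)_{n^3}\qquad\text{in }\Br(k').
\end{equation}
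In the terminology of \cite{CTS2}, the next lemma says that the elementary
obstruction of $Z$ vanishes.

\begin{lemma}\label{lem:retr}
There is a $\Gamma$-equivariant homomorphism $\rho\colon\kb(Z)^*\to\kb^*$ which is
the identity on $\kb^*$.
\end{lemma}

\begin{proof}
Let $\bar Z=Z\times_k\kb$. Since $Z\to S$ is proper with geometrically integral
fibers, the group of units of $\bar Z$ is $\kb^*\times U$, where
$U=\langle\gamma,\delta\rangle$. Every vertical prime divisor of $\bar Z$ is pulled
back from $S_{\kb}$, and hence is principal. So $\Pic(\bar Z)$ equals the Picard
group of the generic fiber. By \eqref{symb}, the class of $\mathcal A$ in
$\Br(\kb(\gamma,\delta))$ is $-(\gamma,\delta)_n$, which has order $n$. Therefore
$\Pic(\bar Z)$ is infinite cyclic, generated by a line bundle $\LL$ of degree $n$ on
the geometric fibers. In particular, the class of $\LL$ is fixed by $\Gamma$.

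Let $Z_1$ be the fiber of $Z$ over $\gamma=\delta=1$. It is the Severi--Brauer
variety of an algebra with class $(a,b)_n$, so it carries a line bundle $\LL_1$ of
degree $n$ defined over $k$. Fix an isomorphism
$\LL|_{\bar Z_1}\cong\LL_1\otimes_k\kb$. The action of each $g\in\Gamma$ on $\bar Z$
lifts to a semilinear automorphism $\theta_g$ of $\LL$. After multiplying
$\theta_g$ by a constant, we may assume that it restricts on $\bar Z_1$ to the
natural action of $g$ on $\LL_1\otimes_k\kb$. A unit of $\bar Z$ restricts to $1$ on
$\bar Z_1$ exactly when it lies in $U$. So the normalized $\theta_g$ is unique up to
multiplication by $U$, and $\theta_g\theta_h$ agrees with $\theta_{gh}$ up to $U$.

Let $\Xi$ be the group, under tensor product, of nonzero rational sections of the
powers $\LL^{\otimes l}$ for $l\in\Z$. It contains $\kb(Z)^*$ as the part with
$l=0$. The maps $\theta_g$ define an action of $\Gamma$ on $W=\Xi/U$, for which
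$\kb(Z)^*\to W$ is equivariant. This action is discrete, because $\LL$, the chosen
isomorphism, and any given section are defined over a finite extension of $k$.
Since $\LL$ freely generates $\Pic(\bar Z)$, taking divisors gives an exact sequence
$$
1\longrightarrow\kb^*\longrightarrow W\longrightarrow\Div(\bar Z)
\longrightarrow0.
$$
It splits by Lemma~\ref{lem:perm}(a). Composing $\kb(Z)^*\to W$ with the resulting
retraction $W\to\kb^*$ gives $\rho$.
\end{proof}

\begin{lemma}\label{lem:inj}
For every discrete torsion $\Gamma$-module $N$, the restriction
$H^i(k,N)\to H^i(k',N)$ is bijective for $i=0$ and injective for all $i$.
\end{lemma}

\begin{proof}
The absolute Galois group of $k'$ maps onto $\Gamma$, which settles $i=0$ and $i=1$.
For $i\ge3$ we have $H^i(k,N)=0$. It remains to treat $i=2$, and we may assume that
$N$ is finite.

Let $T$ be a $k$-torus with cocharacter lattice $\Lambda$. The map
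$\mathrm{id}\otimes\rho$ retracts $T(\kb(Z))=\Lambda\otimes\kb(Z)^*$ onto $T(\kb)$.
So $H^i(k,T)$ injects into $H^i(\Gamma,T(\kb(Z)))$. For $i=1,2$ the latter group
injects into $H^i(k',T)$, since $H^1(\kb(Z),T)=0$.

Now choose an exact sequence $1\to N\to T_1\to T_2\to1$, where $T_1$ and $T_2$ are
tori and $T_1$ is quasi-trivial. For $F=k$ and $F=k'$ it yields an exact sequence
$$
0\longrightarrow H^1(F,T_2)\longrightarrow H^2(F,N)\longrightarrow H^2(F,T_1).
$$
Restriction is injective on the two outer terms, hence on the middle one.
\end{proof}

\section{Proof of the theorem}

With $k$ and $k'$ as in \S\,3, set
$$
K=k((s))((t)),\qquad K'=k'((s))((t)),\qquad
D=(us^{n^2},\,vt^{n^2})_{n^3}\otimes_K(a,b)_n .
$$
Then $\cd(K)=4$ and $\deg(D)=n^4$. Let $A=(u,v)_{n^3}+(a,b)_n\in\Br(k)$. By
\eqref{symb} and bimultiplicativity,
\begin{equation}\label{classD}
[D]\,=\,A+(u,t)_n+(s,v)_n .
\end{equation}
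Clearly $n^3[D]=0$. Also, $n^2[D]=(u,v)_n$, and this class has order $n$: it does so
over $k_0$, and by Lemma~\ref{lem:torsor}(a) none of its nonzero multiples is split
by $k$, hence by $K$. So $D$ has exponent $n^3$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
(a) Let $I,J$ be the standard generators of the first factor of $D$, and put
$\alpha=I^ns^{-1}$ and $\beta=J^nt^{-1}$. Then
$$
\alpha^{n^2}=u,\qquad\beta^{n^2}=v,\qquad\alpha\beta=\zeta_n\beta\alpha .
$$
Hence the $k$-subalgebra of $D$ generated by $\alpha$, $\beta$ and the standard
generators of $(a,b)_n$ is a copy of the division algebra $\Delta$ of
Prop.~\ref{prop:k}, with $u_1=\alpha^n$ and $v_1=\beta^n$. The element $I$ commutes
with $\alpha$, the element $J$ commutes with $\beta$, and
$$
I\beta I^{-1}=\zeta_{n^2}\beta,\qquad J\alpha J^{-1}=\zeta_{n^2}^{-1}\alpha .
$$
So $I$ and $J$ normalize $\Delta$, and they induce on its center $M$ two
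automorphisms $\sigma$ and $\tau$ which generate $G$.

Comparing monomial bases gives
$$
D\,=\,\textstyle\bigoplus_{0\le i,j<n}(\Delta\otimes_kK)\,I^iJ^j .
$$
Here $\Delta\otimes_kK=\Delta((s))((t))$, while $s=\alpha^{-1}I^n$ and
$t=\beta^{-1}J^n$. Thus $D$ is the iterated twisted Laurent series ring
$\Delta((I))((J))$. In particular it is a division ring, and its Laurent series
valuation extends the Henselian valuation of rank two on $K$. The finite sums form
a graded division ring $\grE=\Delta[I^{\pm1},J^{\pm1}]\subseteq D$, whose units are
the monomials $dI^iJ^j$ with $d\in\Delta^*$. Taking the leading term is a
homomorphism $D^*\to\grE^*$ which is the identity on $\grE^*$. Therefore
\begin{equation}\label{commutators}
[D^*,D^*]\cap\grE^*\,=\,[\grE^*,\grE^*].
\end{equation}

By a dimension count, $\Delta\otimes_kK$ is the centralizer of $M\otimes_kK$ in $D$.
Hence $\Nrd_D(d)=N_{M/k}(\Nrd_\Delta(d))$ for $d\in\Delta$. Any $y\in\SL(D)$ has
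value $0$, so $y=dy_1$ with $d\in\Delta^*$ and $y_1\in1+\mathfrak m_D$. Since
$\Nrd_D(d)\in k^*$ and $\Nrd_D(y_1)$ is a principal unit, both reduced norms are
$1$. By Lemma~\ref{lem:known}(c), we have $y_1\in[D^*,D^*]$. With
\eqref{commutators}, this gives
\begin{equation}\label{graded}
\SK(D)\,\cong\,\{d\in\Delta^*\mid N_{M/k}(\Nrd_\Delta(d))=1\}\big/[\grE^*,\grE^*].
\end{equation}

The group $[\grE^*,\grE^*]$ is generated by $[\Delta^*,\Delta^*]$, the commutators
$[I,d]$ and $[J,d]$ for $d\in\Delta^*$, and $[I,J]=\zeta_{n^3}$. Indeed, these
elements generate a normal subgroup of $\grE^*$ modulo which $\Delta^*$, $I$ and
$J$ commute. By Prop.~\ref{prop:k}(a) and Lemma~\ref{lem:known}(b), the map
$\Nrd_\Delta\colon\Delta^*\to M^*$ is surjective, with kernel $[\Delta^*,\Delta^*]$.
It takes $[I,d]$ and $[J,d]$ to $\sigma(w)/w$ and $\tau(w)/w$, where
$w=\Nrd_\Delta(d)$. As $\deg(\Delta)=n^2$, it takes $\zeta_{n^3}$ to
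$\zeta_n=\sigma(v_1)/v_1$. So it maps $[\grE^*,\grE^*]$ onto $I_GM^*$, and
\eqref{graded} becomes
$$
\SK(D)\,\cong\,\Hm(G,M^*).
$$
Under this isomorphism $\zeta_{n^4}$ goes to $\Nrd_\Delta(\zeta_{n^4})=\zeta_{n^2}$.
Now (a) follows from Prop.~\ref{prop:k}(d).

\smallskip
(b) Consider the symbol algebra
$$
D'\,=\,(u\gamma^ns^{n^2},\,v\delta^nt^{n^2})_{n^3}
$$
over $K'$. Expanding as before, we get
$[D']=(u\gamma^n,v\delta^n)_{n^3}+(u,t)_n+(s,v)_n$. By \eqref{relation} and
\eqref{classD}, this is the class of $D\otimes_KK'$. Hence
$D\otimes_KK'\cong M_n(D')$. Write $\zeta=\zeta_{n^4}$. In $M_n(D')$ we have
\begin{equation}\label{zeta}
\zeta\cdot1\,=\,\diag(\zeta_{n^3},1,\ldots,1)\cdot
\prod_{i=2}^n\diag(\zeta^{-1},1,\ldots,1,\zeta,1,\ldots,1),
\end{equation}
where the entry $\zeta$ is in position $i$. Each factor in the last product is the
commutator of a diagonal matrix and a permutation matrix. The first factor is the
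commutator of $\diag(I',1,\ldots,1)$ and $\diag(J',1,\ldots,1)$, where $I',J'$ are
the standard generators of $D'$. So the generator of $\SK(D)$ becomes trivial over
$K'$.

\smallskip
(c) Compare the Hochschild--Serre spectral sequences
$$
E_2^{i,j}=H^i\big(k,H^j(\widehat\Z^2,N)\big)\Rightarrow H^{i+j}(K,N)
$$
and
$$
{}'E_2^{i,j}=H^i\big(k',H^j(\widehat\Z^2,N)\big)\Rightarrow H^{i+j}(K',N).
$$
By Lemma~\ref{lem:inj}, the map $E_2^{i,j}\to{}'E_2^{i,j}$ is injective, and it is
bijective for $i=0$. We claim that $E_\infty^{i,j}\to{}'E_\infty^{i,j}$ is
injective.

For $i\ge3$ the source is zero. For $i=0,1$ the $E_\infty$-terms are subgroups of
the $E_2$-terms. For $i=2$ they are subgroups of $E_2^{2,j}/d_2E_2^{0,j+1}$ and
${}'E_2^{2,j}/d_2({}'E_2^{0,j+1})$, and the first of these quotients injects into
the second because $E_2^{0,j+1}={}'E_2^{0,j+1}$. This proves the claim. Thus
restriction is injective on the graded pieces of a finite filtration of
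$H^*(K,N)$, and (c) follows.

\smallskip
(d) Take coefficients in $\Z/m\Z$ or in $\Q/\Z$. Let $\partial$ send a class of
degree $4$ to its coefficient of $(s)(t)$ in \eqref{laurent}, viewed in the Brauer
group of the residue field. Since $\cd(k)=2$, the map
$\partial\colon H^4(K)\to\Br(k)$ is injective.

Suppose that $\eta\in H^4(K)$ satisfies $\eta_{K'}=r[D]\cup\xi$, where $\xi$ lies in
$H^2(K',\Z/m\Z)$. (For the second quotient, $\xi$ is the Galois symbol of an element
of $K_2(K')$, and the equality is read in $H^4(K',\Q/\Z)$.) By \eqref{laurent},
$$
\xi\,=\,\xi_0+(c)(s)+(c')(t)+l\,(s)(t),
$$
with $\xi_0\in H^2(k',\Z/m\Z)$, $c,c'\in k'^*$ and $l\in\Z$. Using \eqref{classD} and
$(s)(s)=(t)(t)=0$, we obtain
\begin{equation}\label{residue}
(\partial\eta)_{k'}\,=\,r\big(lA+(u,c)_n+(v,c')_n\big)\qquad\text{in }\Br(k').
\end{equation}
Every term of \eqref{residue} lies in the subgroup $H^2(\Gamma,\kb(Z)^*)$ of
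$\Br(k')$. The map $\rho$ of Lemma~\ref{lem:retr} induces a homomorphism from this
subgroup to $\Br(k)$ which is the identity on $\Br(k)$. Being equivariant, $\rho$
maps $k'^*$ to $k^*$. The class $(u,c)_n$ is the cup product of
$c\in H^0(\Gamma,\kb(Z)^*)$ with a class in $H^2(\Gamma,\Z)$ depending only on $u$,
so it is sent to $(u,\rho(c))_n$. The same applies to $(v,c')_n$. Hence
$$
\partial\eta\,=\,r\big(lA+(u,\rho(c))_n+(v,\rho(c'))_n\big)\,=\,
\partial\big(r[D]\cup\xi_1\big),
$$
where $\xi_1$ is the Galois symbol of $\{\rho(c),s\}+\{\rho(c'),t\}+l\{s,t\}$ in
$K_2(K)$. As $\partial$ is injective on $H^4(K)$, we conclude that
$\eta=r[D]\cup\xi_1$. This proves (d) for both quotients.
\end{proof}

We can now state the consequence for invariants. Let $\mathcal H$ be any one of the
following functors on field extensions $F/K$: the functor $H^j(F,N)$, for some
$j\ge0$ and some discrete torsion Galois module $N$ over $K$; or one of the
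quotients in Th.~\ref{th:main}(d), formed over $F$.

\begin{corollary}\label{cor:inv}
Let $f_F\colon\SL(D\otimes_KF)\to\mathcal H(F)$ be maps of sets, natural in $F$.
Suppose that each $f_F$ factors through $\SK(D\otimes_KF)$, or that each $f_F$ is
constant on $R$-equivalence classes. Then $f_K$ is constant.
\end{corollary}

\begin{proof}
Let $y\in\SL(D)$. By Th.~\ref{th:main}(b), $y$ is a product of commutators in
$(D\otimes_KK')^*$. Joining the entries of each commutator to $1$ by lines shows
that $y$ is also $R$-equivalent to $1$ over $K'$. Under either hypothesis, then,
$f_K(y)-f_K(1)$ restricts to $0$ in $\mathcal H(K')$. By (c) and (d) of the theorem,
$f_K(y)=f_K(1)$.
\end{proof}

In particular, the homomorphism \eqref{suslinmap}, and the homomorphisms from $\SK$
to degree four cohomology and its quotients constructed in \cite{S1}, \cite{S2},
\cite{KL} and \cite{K}, are zero on $\SK(D)\cong\Z/n\Z$. The corollary also applies
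to the evaluation at rational points of any unramified cohomology class of the
algebraic group defined by $\SL(D)$, since such evaluation is constant on
$R$-equivalence classes. By Voskresenski\u\i's theorem \cite[\S\,18]{V}, the group of
$R$-equivalence classes of $K$-points is $\SK(D)$, so there are exactly $n$ of them.

\section{Examples}

We close with the smallest case of the theorem and with a variant which shows the
role of the factor $(a,b)_n$.

\begin{example}
For $n=2$, the algebra
$$
D\,=\,(us^4,\,vt^4)_8\otimes_K(a,b)_2
$$
has degree $16$ and exponent $8$, and $\SK(D)\cong\Z/2\Z$. The central element
$\zeta_8$ is a commutator in $D^*$, while $\zeta_{16}$ is not a product of
commutators. By \eqref{zeta}, the element $\zeta_{16}$ becomes a product of two
commutators over $K'$, although no Galois cohomology class of $K$ with torsion
coefficients is lost in passing to $K'$.
\end{example}

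\begin{example}
Let $D_1=(us^{n^2},\,vt^{n^2})_{n^3}$, over the same field $K$. The proof of
Th.~\ref{th:main}(a) applies with $\Delta$ replaced by $\Delta_1=(u_1,v_1)_n$. This
algebra has the same center and the same exponent as $\Delta$, but its degree is
$n$ instead of $n^2$. The commutator $[I,J]=\zeta_{n^3}$ now has reduced norm
$\zeta_{n^2}$ in $\Delta_1$. Hence
$$
\SK(D_1)\,\cong\,\Hm(G,M^*)\big/\langle\zeta_{n^2}\rangle\,=\,1 .
$$
So the whole of $\SK(D)$ is accounted for by the excess of the index of $\Delta$ over
its exponent. The extension $K'/K$ removes this excess, because \eqref{relation}
makes $\Delta$ Brauer equivalent over $Mk'$ to the single symbol algebra
$(u_1\gamma,v_1\delta)_n$.
\end{example}

\end{document}
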